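\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ab}{\mathrm{abs}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Wegner estimate for arbitrary discrete alloys]{Wegner estimate for discrete alloy-type models with arbitrary single site potential and arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
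We prove a Wegner estimate for discrete alloy-type Schr\"odinger operators on $\ell^2(\ZZ^d)$, $d\ge2$. It holds at all energies, for every non-zero finitely supported single site potential and for all bounded non-constant i.i.d.\ coupling constants. Thus the single site potential may change sign while the couplings are Bernoulli variables. It follows that the integrated density of states is log-H\"older continuous of every order. In dimension one these statements are false.
\end{abstract}

\maketitle

\section{Main results}

We consider the operators $H_\omega=\Delta+V_0+V_\omega$ on $\ell^2(\ZZ^d)$. Here $(\Delta\psi)(x)=\sum_{y\sim x}\psi(y)$, the background $V_0$ is any bounded real potential, and
\[
V_\omega(x)=\sum_{k\in\ZZ^d}\omega_k\,u(x-k).
\]
The single site potential $u\colon\ZZ^d\to\RR$ has finite, non-empty support. The coupling constants $\omega_k$ are i.i.d., and their law $\mu$ has bounded support containing at least two points. Nothing else is assumed. Let $H_{\omega,L}$ be the restriction of $H_\omega$ to $\Lambda_L=[0,L]^d\cap\ZZ^d$.

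\begin{thm}\label{t:main}
Let $d\ge2$. For all $p,\gamma>0$ there is an $L_0$ such that for all $E\in\RR$, $L\ge L_0$ and $0<\epsilon\le e^{-L_0}$
\[
\EE\big\{\Tr\big[\chi_{[E-\epsilon,E+\epsilon]}(H_{\omega,L})\big]\big\}\le\gamma+L^d\,|\log\epsilon|^{-p}.
\]
\end{thm}

\begin{rem}
\begin{enumerate}
\item The main point is that neither monotonicity nor regularity is available. The sign of $u$ is arbitrary, its mean may vanish, and $\mu$ may consist of two atoms.
\item The energy and the strength of the disorder are arbitrary. No localisation is assumed.
\item If $\mu$ has an atom, no bound can tend to zero with $\epsilon$ at fixed $L$. For $\epsilon=e^{-L^\beta}$, with any $\beta>0$, the theorem shows that the expectation tends to zero as $L\to\infty$, uniformly in $E$.
\item $L_0$ depends on $p,\gamma,d,u,\mu$ and $\|V_0\|_\infty$. One step of the proof uses compactness, so we get no explicit value.
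\end{enumerate}
\end{rem}

Dividing by the volume we obtain

\begin{cor}\label{c:ids}
Let $d\ge2$, let $V_0$ be periodic and let $N$ be the integrated density of states. For every $p$ there is a $C_p$ such that
\[
N(E+\epsilon)-N(E-\epsilon)\le C_p\,|\log\epsilon|^{-p}\qquad(E\in\RR,\ 0<\epsilon\le1/2).
\]
\end{cor}

For resonances which are confined to a box we get a stretched exponential bound.

\begin{thm}\label{t:quasi}
Let $d\ge2$. There is a $\kappa>0$ such that for every $\beta\in(0,1]$, all $L\ge L_0(\beta)$ and all $E\in\RR$
\[
\PP\big\{\exists\,\psi\ne0:\ \supp\psi\subset\Lambda_L,\ \|(H_\omega-E)\psi\|\le e^{-L^\beta}\|\psi\|\big\}\le\exp(-L^{\kappa\beta}).
\]
\end{thm}

The condition on the dimension cannot be dropped.

\begin{thm}\label{t:one}
Let $d=1$, $V_0=0$, $u=\frac34(\delta_1-\delta_0)$, $E=\frac52$, and let $\omega_k=\pm1$ with equal probabilities. Then $N(E+\epsilon)-N(E-\epsilon)\ge c|\log\epsilon|^{-2}$ for small $\epsilon$. For $\beta<1/2$ the probability in Theorem~\ref{t:quasi} stays bounded away from zero.
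\end{thm}

We now compare these statements with earlier work. Wegner's bound \cite{Wegner} concerns $u=\delta_0$ and a law with bounded density. Veseli\'c \cite{Veselic} admitted every finitely supported $u$, provided $\mu$ has a density of bounded variation. His bound is linear in $\epsilon$ and polynomial in $L$, and was extended to exponentially decaying $u$ in \cite{LPTV}. The localisation proofs for sign-changing models in \cite{ETV,Krueger,ESS} also need a regular law.

For singular laws the Wegner estimate for $u=\delta_0$ in dimension one is due to Carmona, Klein and Martinelli \cite{CKM}. Theorem~\ref{t:one} shows that it does not survive a change of sign of $u$. In higher dimension the method of Bourgain and Kenig \cite{BK}, developed in \cite{GK,DS,LZ,Li} and recently carried to all lattice dimensions by Li, Liu and Zhang \cite{LLZ}, proves Wegner estimates inside a multiscale induction. It is therefore confined to the localised regime. It also relies on monotonicity, through Sperner's lemma. The bound which applies to all our models at all energies is that of Craig and Simon \cite{CS}, namely Corollary~\ref{c:ids} with $p=1$. For general ergodic potentials it is optimal \cite{Gan}.

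The proof has three parts. In Section~\ref{s:harnack} we prove a Harnack inequality for approximate solutions at a fixed energy: they cannot drop abruptly. In Sections~\ref{s:generic} and~\ref{s:local} we show that a block is unlikely to be resonant, whatever surrounds it. Here a dimension count replaces Sperner's lemma. In Section~\ref{s:proof} we observe that a decaying approximate eigenfunction passes through many orders of magnitude. Each of them requires a resonant block, and the probabilities of these events multiply.

Several tools have predecessors. Propagation along diagonal lines was used in \cite{DS} and, for fixed boundary data, in \cite{LSZ}. The choice of a sparse cross-section and the union bound over records of cuts appear, for $u=\delta_0$, in \cite{LLZ}. Lemma~\ref{l:uniform} is an algebraic version of the latter device. The decoupling in Lemma~\ref{l:LO} is that of \cite{CTV}.

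\section{An abstract setting with absorbing sites}

Up to Section~\ref{s:proof} we assume $d\ge2$. Let $Q_n(x)$ and $B_R(x)$ be the closed lattice balls in the maximum and the Euclidean norm; we omit $x=0$. Put $S=\supp u\subset Q_m$ and $|\psi|_\Gamma=\max_\Gamma|\psi|$. Constants $C,c>0$ depend only on $d,u,\mu,\|V_0\|_\infty$ unless indicated, and may change from line to line. We may assume $|E|\le C$.

For some $\delta>0$, the law $\mu$ is a mixture of two-point laws whose atoms are at least $\delta$ apart and have mass at least $\delta$, cf.\ \cite{AGKW}. Indeed, let $\mu_-$ and $\mu_+$ be one half of the restrictions of $\mu$ to the lowest and the highest quarter of the convex hull of its support. Pair $\mu_-$ with the upper half of $\mu-\mu_+$, and $\mu_+$ with the lower half of $\mu-\mu_-$. After conditioning on the mixing parameters we may therefore assume that the $\omega_k$ are independent and uniformly bounded, with two-point laws of this kind. All estimates are uniform in these laws. An event has a certain probability \emph{in $\Gamma$} if this is true conditionally on any values of $\omega_k$, $k\notin\Gamma$.

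A \emph{medium} is a matrix $A=\Delta+q$ on $\ell^2(\Lambda)$, with $\Lambda\subset\ZZ^d$ finite. Each site is, non-randomly, either \emph{regular} or \emph{absorbing}:
\[
q(x)=V_0(x)+V_\omega(x)-E+\ii\eta\quad\text{or}\quad q(x)=\ii,\qquad 0<\eta\le1/2 .
\]
The set of absorbing sites is called $\ab$. Making all sites of $P$ absorbing gives the medium $A^P$. The inverses $G$ and $G^P$ are symmetric matrices. Put
\[
\|f\|_{*,X}^2=\sum_{x\in\Lambda\setminus X}\frac{|f(x)|^2}{\im q(x)},\qquad\|f\|_*=\|f\|_{*,\emptyset}.
\]
Then $\|f\|\le\|f\|_*$, and further absorbing sites decrease $\|f\|_*$. The identity $\im\langle\psi,A\psi\rangle=\sum\im q\,|\psi|^2$ gives
\begin{equation}\label{e:ward}
\|\chi_{\ab}Gf\|\le\|f\|_*,\qquad\|\chi_{\ab}G\delta_y\|^2\le|G(y,y)|.
\end{equation}

We use two elementary facts. The first is the \emph{cone property}. Let $e$ be a unit lattice vector and $|(A\psi)(x+e)|\le|\psi(x)|/2$. Then $|\psi(x')|\ge c|\psi(x)|$ for some $x'\ne x$ which equals or neighbours $x+e$. Iterating gives a \emph{cone path} in direction $e$.

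The second is that every finite family of linear forms on $\CC^s$ contains a \emph{dominating} subfamily of at most $s$ members. This means that each form is a combination of these with coefficients of modulus at most one. (Take a basis of the span with maximal volume and use Cramer's rule.)

\section{A Harnack inequality}\label{s:harnack}

The set $X$ in the next statement consists of sites where no equation is imposed.

\begin{prop}\label{p:harnack}
There is a $C_0$ with the following property. Let $R\ge C_0$, $B_{2R}(w)\subset\Lambda\setminus X$ and $|X|\le R^{1/5}$. With probability at least $1-e^{-c\sqrt R}$ in $B_{2R}(w)$, all $\psi\in\ell^2(\Lambda)$ satisfy
\[
|\psi|_{B_{R+1}(w)}\le e^{R^{C_0}}\big(|\psi|_{B_R(w)}+\|A\psi\|_{*,X}+|\psi|_{\ab\cap B_{2R}(w)}\big).
\]
\end{prop}

Using the radii $R,R+1,\dots$ we can pass from $B_R(w)$ to any larger concentric ball whose double lies in $\Lambda\setminus X$. The exceptional probability is still $e^{-c\sqrt R}$. We call this \emph{inflating} the ball.

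\begin{cor}\label{c:shell}
Let $C_0\le\ell\le r$, $B_{40r}\subset\Lambda$, $X\subset B_r$, $|X|\le\ell^{1/5}$, and let $w$ lie in the shell $\mathcal S=B_{30r}\setminus B_{4r}$. With probability at least $1-e^{-c\sqrt\ell}$ in $B_{40r}$, all $\psi$ satisfy
\[
|\psi|_{\mathcal S}\le C_r\big(|\psi|_{B_\ell(w)}+\|A\psi\|_{*,X}+|\psi|_{\ab\cap B_{40r}\setminus B_r}\big).
\]
\end{cor}

\begin{proof}
Inflate $B_\ell(w)$ to radius $r$. Then apply Proposition~\ref{p:harnack} with $R=r$ at all points of $\mathcal S$, which is connected since $d\ge2$.
\end{proof}

We reduce the proposition to half spaces. Let $\nu\in\RR^d$ have rationally independent coordinates with $\nu_1=1>|\nu_i|$ for $i\ge2$. In this section sites are ordered by the value of $\nu\cdot x$, and $a$ is the last point of $S$. Define the layers $\Sigma_j=\{x:j-\frac12\le\nu\cdot x<j+\frac12\}=\Sigma_0+je_1$, and write $\Sigma_{<j}$, $\Sigma_{\le j}$, $\Sigma_{>j}$ for their unions. Let $n$ be large, $Q_n\subset\Lambda\setminus X$ and $|X|\le\sqrt n$. We shall show that, with probability at least $1-e^{-cn}$ in $Q_n$, all $\psi$ satisfy
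\begin{equation}\label{e:half}
|\psi(0)|\le K_n\big(|\psi|_{Q_n\cap(\Sigma_{<0}\cup\,\ab)}+\|A\psi\|_{*,X}\big),\qquad K_n=e^{Cn^d},
\end{equation}
uniformly in $\nu$.

This implies Proposition~\ref{p:harnack}. Take $n=\lfloor\sqrt R/2d\rfloor$, $R'\in[R,R+1]$, and a site $x$ with $R'<|x-w|\le R'+1/(10d)$. After a lattice symmetry, choose $\nu$ very close to $(x-w)/|x-w|_\infty$. For $y\in Q_n(x)$ with $\nu\cdot(y-x)<-\frac12$ we get
\[
|y-w|^2\le\big(R'+\tfrac1{10d}\big)^2-\tfrac45R'd^{-1/2}+dn^2\le R'^2 .
\]
So \eqref{e:half}, centred at each such $x$, increases the radius by $1/(10d)$. Repeat this $10d$ times. Note that \eqref{e:half} with \emph{any} constant $K_n$ depending only on $n$ already yields Corollary~\ref{c:shell}.

\subsection*{The response property}
For $h\le n/2$ let
\[
\Omega_h=\Big\{x:x_1\ge-h,\ x_1+\sum_{i\ge2}|x_i|\le h\Big\}\subset Q_n .
\]
The \emph{base} of this pyramid is its part with $x_1\in\{-h,1-h\}$. If $z\in\Omega_h$ is not in the base, then $z-e_1$ and its neighbours other than $z$ lie in $\Omega_h$, precede $z$ and have smaller first coordinate. Given $h$ and $j$, let $D$ be the set of sites of $\Omega_h$ which lie in $\Sigma_{<j}$, or are absorbing, or lie in the base and in $\Sigma_{\le j+1}$. Put $P=D\cup(\Omega_h\cap\Sigma_j)$.

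Call $Y\subset P\setminus D$ \emph{admissible} if, in the maximum norm, its points are more than $2m$ apart and at distance at least $\sqrt n$ from the base and from the complement of $\Omega_h$. For $y\in Y$ the coupling $\omega_{y-a}$ acts only on $y-a+S\subset P$. Hence $G^P$ does not depend on it. The \emph{cells} $S_y=(y-a+S)\setminus D$ are disjoint subsets of $\Sigma_j$.

We say that $\mathbf R(\tau)$ holds at scale $n$ if the following is true for every medium and all such data, with $c$ independent of $n$. With probability at least $1-e^{-c|Y|}$ in $Q_n$ there is a $Y'\subset Y$ with $|Y'|\ge c|Y|$ and
\begin{equation}\label{e:resp}
\|\chi_PG^Pf\|\ge e^{-\tau}\|f\|\quad\text{whenever }\supp f\subset\bigcup_{y\in Y'}S_y .
\end{equation}

\begin{lem}\label{l:reduction}
If $\mathbf R(\tau)$ holds with $\tau\ge n^2$, then \eqref{e:half} holds with $K_n=e^{C\tau}$.
\end{lem}

\begin{proof}
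Put $\theta_i=e^{-4i\tau}$, $i_0=8d+10$ and $h_*=\lfloor n/2i_0\rfloor$. Suppose that $\psi(0)=1$ and that the bracket in \eqref{e:half} is at most $\theta_{i_0}$.

\emph{Step 1: choice of a layer.} Let $s(j,i)$ be the number of $x\in\Omega_{ih_*}\cap\Sigma_{\le j}$ with $|\psi(x)|>\theta_i$. Then $s(-1,i)=0$, and a cone path in direction $-e_1$ gives $s(0,1)\ge cn$. Let $(j,i)$ maximise $s(j,i)n^{-j/4-i/8}$ over $j\ge0$, $1\le i\le i_0$, and put $s=s(j,i)$. As $s\le(2n+1)^d$, we have $j\le C$ and $i<i_0$. Moreover
\[
s\ge cn,\qquad s(j-1,i+1)\le n^{-1/8}s,\qquad s(j+1,i+1)\le n^{3/8}s .
\]
The bases of $\Omega_h$ with even $h\in[(i+\frac12)h_*,(i+1)h_*]$ are disjoint, and there are at least $cn$ of them. So for one such $h$ the set $T=\{x\in D:|\psi(x)|>\theta_{i+1}\}$ has at most $Cn^{-1/8}s$ points. On the other hand $|\psi|>\theta_i$ at $s/2$ or more sites of $\Sigma_j\cap\Omega_{ih_*}$.

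\emph{Step 2: few parameters.} Replace $\psi$ by zero on $T$, and let $X'$ consist of $X$, $T$ and the neighbours of $T$ in $\Lambda$. Now
\begin{equation}\label{e:small}
|\psi|_D\le\theta_{i+1},\qquad\|A\psi\|_{*,X'}\le\theta_{i+1}.
\end{equation}
Let $\zeta=\chi_{X'}A\psi\in\CC^{X'}$. Define non-random linear forms on $\CC^{X'}$ by $\lambda_x=0$ for $x\in D$ and
\[
\lambda_z(\zeta)=\zeta(z-e_1)-\sum_{x\sim z-e_1,\ x\ne z}\lambda_x(\zeta)\qquad(z\in P\setminus D).
\]
This is the equation at $z-e_1\in D$ without its small terms. Thus
\begin{equation}\label{e:lambda}
|\psi(x)-\lambda_x(\zeta)|\le C^n\theta_{i+1}\qquad(x\in P).
\end{equation}
Put $\theta=e^{-\tau}\theta_i$. Among the forms $\lambda_x$ with $x\in\Sigma_j\cap\Omega_{ih_*}$ and $|\lambda_x(\zeta)|\le\theta$ choose a dominating subfamily, indexed by $T'$. Let $F$ be the set of $x\in\Sigma_j\cap\Omega_{ih_*}$ for which $\lambda_x$ is \emph{not} a combination of this subfamily with coefficients of modulus at most one. Then $|\lambda_x(\zeta)|>\theta$ on $F$. By \eqref{e:lambda}, $F$ contains all sites of $\Sigma_j\cap\Omega_{ih_*}$ with $|\psi|>\theta_i$. Hence
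\[
|F|\ge cn,\qquad|T|,|T'|,|X'|\le Cn^{-1/8}|F|.
\]
The data $(i,j,h,T,T')$ determine $X'$, $\lambda$ and $F$. For a given value of $|F|$ there are at most $\exp(Cn^{-1/8}|F|\log n)$ such data. So it suffices to fix the data and to bound by $e^{-c|F|}$ the probability that some $\psi$ satisfies \eqref{e:small} and $|\lambda_x(\zeta)|>\theta$ on $F$.

\emph{Step 3: many equations.} Choose an admissible $Y\subset F$ with $|Y|\ge c|F|$. By $\mathbf R(\tau)$ we may assume that there is a set $Y'$ as in \eqref{e:resp}, chosen as a function of $G^P$. Condition on all couplings except $\omega_{y-a}$, $y\in Y'$. Insert \eqref{e:lambda} into
\[
\chi_P\psi=\chi_PG^P\big(A\psi+(\ii-q)\chi_P\psi\big)
\]
and use \eqref{e:ward}. For $f(x)=\sum_{y\in Y'}\omega_{y-a}u(x-y+a)\lambda_x(\zeta)$ this shows that $\chi_PG^Pf$ is within $C^n\theta_{i+1}$ of a linear function of $\zeta$ which is fixed by the conditioning. Apply the left inverse provided by \eqref{e:resp} and evaluate at $y$. We obtain fixed linear forms $\lambda'_y$ such that
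\[
f_y:=u(a)\,\omega_{y-a}\lambda_y-\lambda_y'\quad\text{satisfies}\quad|f_y(\zeta)|\le e^{-\tau}\theta\qquad(y\in Y').
\]
Let $Y''\subset Y'$ index a dominating subfamily of the $f_y$, and let $\mathcal P$ be the set where $|f_y|\le e^{-\tau}\theta$ for all $y\in Y''$. This set depends only on $Y''$ and on $\omega_{y-a}$, $y\in Y''$. For $y\in Y'\setminus Y''$ we have
\[
\sup_{\mathcal P}|\lambda_y|>\theta,\qquad\sup_{\mathcal P}|f_y|\le|X'|e^{-\tau}\theta .
\]
Given $\mathcal P$, this is possible for at most one value of $\omega_{y-a}$. Summing over $Y''$, the probability is at most $(|Y'|+1)^{|X'|}(1-\delta)^{|Y'|-|X'|}\le e^{-c|F|}$.
\end{proof}

We prove $\mathbf R(\tau)$ twice. The first proof gives a poor constant, but it provides the input for the second.

\begin{lem}\label{l:poor}
$\mathbf R(\tau)$ holds for some $\tau$ depending only on $n$.
\end{lem}

\begin{proof}
List $(\Omega_h\cap\Sigma_{j+1})\setminus P$ in increasing order as $z_1,\dots,z_J$. Put $P_s=P\cup\{z_1,\dots,z_{s-1}\}$ and $G_s=G^{P_s}$. Let $\vartheta_J=n^{-2d}$ and $\vartheta_{s-1}=\vartheta_s^4$. Call $z_s$ \emph{bad} if there is an $f$ supported in $P_s$ with
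\[
\|f\|\le2,\qquad\|\chi_{P_s}G_sf\|\le\vartheta_s^3,\qquad|(G_sf)(z_s)|\ge\vartheta_s .
\]
Let $z_s\in S_y+e_1$ for some $y\in Y$. The coupling $\omega_{z_s-a}$ enters $A^{P_s}$ only at $z_s$, and does not enter $A^{P_{s'}}$ for $s'>s$. Suppose that $z_s$ is bad for both its values, with $G_s,f$ and $G_s',f'$. By the resolvent identity
\[
4\vartheta_s^3\ge|f'^{\,T}(G_s-G_s')f|\ge\delta|u(a)|\,|(G_s'f')(z_s)(G_sf)(z_s)|\ge\delta|u(a)|\vartheta_s^2,
\]
which is false. Exposing these couplings in decreasing order, each such $z_s$ is thus good with conditional probability at least $\delta$. Let $Y'$ consist of those $y$ for which $S_y+e_1$ contains no bad site. It dominates a Bernoulli subset of $Y$ of density $\delta^{|S|}$, and so has the required size with the required probability.

Let $f$ be supported in the cells of $Y'$ with $\|f\|=1$, put $\phi=G^Pf$, and suppose $\|\chi_P\phi\|\le\vartheta_0$. We show by induction that $|\phi(z_s)|\le\vartheta_s$. If $f(z_s-e_1)=0$, the equation at $z_s-e_1$ gives $|\phi(z_s)|\le C\vartheta_{s-1}$. Otherwise $z_s$ is good, and we use $\phi=G_s(f+(\ii-q)\chi_{P_s\setminus P}\phi)$. Hence $|\phi|\le n^{-2d}$ on $\Omega_h\cap\Sigma_{\le j+1}$. Then $f=A^P\phi$ is at most $Cn^{-2d}$ on the cells, a contradiction.
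\end{proof}

By Lemmas~\ref{l:reduction} and~\ref{l:poor}, Corollary~\ref{c:shell} is now available.

\begin{lem}
$\mathbf R(\tau)$ holds with $\tau=Cn^d$.
\end{lem}

\begin{proof}
Let $g=\chi_PG^P\chi_P$, so that $\|g\|\le1$. Let $g_y$ be its restriction to $\ell^2(S_y)$ and $\sigma_y$ the least singular value of $g_y$. Apply Corollary~\ref{c:shell} to $A^P$, centred at $y$, with $X=S_y$, a large constant $\ell=r$, and $B_r(w)\subset P$. With probability at least $1/2$ in $B_{40r}(y)$, every $\phi=G^Pf$ with $\supp f\subset S_y$ is bounded by $C\|g_yf\|$ on the shell. A cone path in direction $e_1$ which starts in $\Sigma_{>j}$ stays there and meets no source. So the same bound holds at all neighbours of $S_y$, and $\|f\|\le C\|g_yf\|$. Thus $\EE\sigma_y^2\ge c$, conditionally on the couplings outside $B_{40r}(y)$.

Changing one coupling changes $g^*g$ by at most $2|S|$ in trace norm. Hence it changes $\sum_y\sigma_y^2$ by at most $2|S|$. Apply the bounded differences inequality to the at most $C|Y|$ couplings in $\bigcup_yB_{40r}(y)$. With probability at least $1-e^{-c|Y|}$, there are $c_1|Y|$ or more cells with $\sigma_y\ge c_1$.

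We select among these greedily. If $s$ cells have been chosen and $\Pi$ projects onto the sum of the ranges of their $g_y$, then $\sum_y\|\Pi g_y\|^2\le s|S|$. As long as $s|S|<c_1^3|Y|/4$, there is therefore a further cell with $\sigma_y\ge c_1$ and $\|\Pi g_y\|\le c_1/2$. For it $\|(1-\Pi)g_yf\|\ge c_1\|f\|/2$. On the union of the selected cells the product of the singular values of $g$ is at least $(c_1/2)^{|S||Y|}$. Since none exceeds one, \eqref{e:resp} follows.
\end{proof}

Together with Lemma~\ref{l:reduction} this proves \eqref{e:half} and Proposition~\ref{p:harnack}.

\section{Generic behaviour of solutions}\label{s:generic}

In this section all sites are regular and $\eta=0$ is allowed. A \emph{solution} on a cube $\Gamma$ is a map $\Phi\colon\Gamma\to\CC^s$ with $(\Delta+q)\Phi=0$ at the interior sites. Let $N_\ell(\Phi)$ be the number of balls $B_\ell(w)\subset\Gamma$ on which the values of $\Phi$ do not span $\CC^s$.

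A \emph{line} is a set $x+\ZZ v$ with $v=e_1-e_2$. We order lines lexicographically by $(x_1+x_2,x_3,\dots,x_d)$, and sites first by their line and then by $x_1$. The \emph{first} and \emph{last face} of $S$ are its intersections with the first and the last line meeting it. Let $\sigma(a)=(-1)^{a_1}$ on the last face and $\sigma(a)=0$ on the rest of $S$. Put
\[
\cD\Phi(y)=\sum_{a\in S}\sigma(a)u(a)\Phi(y+a),
\]
and define $\cD'$ in the same way with the first face. A constructible set $\cZ\subset\CC^{n_0}\times(\CC^s)^S$ is \emph{thin} if for all $(\pi,\varphi)$ the set
\begin{equation}\label{e:fibre}
\{\xi\in\CC^s:(\pi,\varphi+\sigma\xi)\in\cZ\}
\end{equation}
is not Zariski dense. The sets \eqref{e:fibre} then lie in hypersurfaces of bounded degree: multiply those defining polynomials of $\cZ$ which do not vanish identically in $\xi$.

\begin{prop}\label{p:generic}
For each $\ell$ there is a $c_\ell>0$ such that, for every $\varepsilon>0$, every thin $\cZ$ and every sufficiently large cube $\Gamma$, the following holds with probability at least $1-\varepsilon$. We count only sites $y$ with $y+S\subset\Gamma$.
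\begin{enumerate}[(a)]
\item Every scalar solution has $\cD\phi(y)\ne0$ for at least $c_\ell(|\Gamma|-N_\ell(\phi))-\varepsilon|\Gamma|$ sites.
\item For every $\pi$ and every $\CC^s$-valued solution, $(\pi,\Phi(y+\cdot)|_S)\in\cZ$ for at most $2N_\ell(\Phi)+\varepsilon|\Gamma|$ sites.
\end{enumerate}
\end{prop}

The \emph{Cauchy problem at level $h$} prescribes $\Phi$ for $x_1\in\{h,h+1\}$ and solves the equation upwards. In this problem only the couplings with $k_1>h+m$ are regarded as random. The first lemma passes from fixed Cauchy data to all solutions.

\begin{lem}\label{l:uniform}
Let $b>m$, and let $g$ be a $[-1,1]$-valued function of $\pi\in\CC^{n_0}$ and $\Phi(y+\cdot)|_{Q_b}$ which depends only on which of finitely many given polynomials vanish. Suppose that $\EE g\le0$ for all $y$, all $\pi$ and every Cauchy problem at level $y_1-b$. Then, with probability tending to one as $|\Gamma|\to\infty$, all $\pi$ and all solutions on $\Gamma$ satisfy $\sum_yg\le\varepsilon|\Gamma|$.
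\end{lem}

\begin{proof}
Let $r$ be the side of $\Gamma$. Sites near the boundary are negligible, and it suffices to treat one coset of $(10b\ZZ)^d$. Attach to $y$ the couplings with $k\in Q_{4b}(y)$ and $k_1>y_1-b+m$. Freeze the unattached couplings and go through the sites $y$ in order of increasing $y_1$.

A solution is a linear function of its values on the two lowest levels and the lateral faces of $\Gamma$. Together with $\pi$ these form a point $\xi\in\CC^n$, $n\le C'r^{d-1}$. At the site $y$, substitute all possible values of its couplings into the given polynomials. This gives a list of at most $J$ polynomials in $\xi$, of degree at most $\Delta_0$, which depends only on earlier couplings. Here $C',J,\Delta_0$ do not depend on $r$.

Given $\xi$, start with $Z=\CC^n$ and go through the lists. Whenever a polynomial vanishes at $\xi$ but not identically on $Z$, replace $Z$ by an irreducible component through $\xi$ of its zero set in $Z$. This happens at most $n$ times. The positions where it happens form the \emph{record}. After the list of $y$, a generic point of $Z$ gives the same value of $g$ as $\xi$, whatever the couplings of $y$ are.

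Now fix one of the at most $(Jr^d+1)^n$ records and run the procedure without knowing $\xi$. At each recorded position pick a component at random, with probability proportional to its degree. Stop if the cut is empty or does not reduce $Z$. The generic points are predictable. By Azuma's inequality, the average of $g$ at these points exceeds $\varepsilon/2$ with probability at most $e^{-c'r^d}$. By B\'ezout's inequality the degrees of the components add up to at most $\Delta_0\deg Z$. So the chain belonging to any given $\xi$ with this record is picked with probability at least $\Delta_0^{-n}$. The exceptional probability is therefore at most $\Delta_0^n(Jr^d+1)^ne^{-c'r^d}$, which tends to zero.
\end{proof}

The recursion for the Cauchy problem reads
\[
\Phi(z)=-\Phi(z-v)-q(z-e_1)\Phi(z-e_1)-\dots,
\]
where the omitted terms are values of $\Phi$ on earlier lines. Hence $\Phi(z)$ depends only on the potential at $z-e_1$ and at earlier sites. This has two consequences at heights more than $2m+1$ above the initial level.
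\begin{enumerate}[(i)]
\item Let $\lambda\phi$ be a linear combination of values of a scalar solution, and let $z$ be the last site occurring in it. Let $k+S$ have first site $z-e_1$. Then $\lambda\phi$ is affine in $\omega_k$, with slope a non-zero multiple of $\phi(z-e_1)$. So $\PP\{\lambda\phi\ne0\}\ge\delta\,\PP\{\phi(z-e_1)\ne0\}$.
\item Let $\mathcal L$ be a line, and consider the couplings for which the first face of $k+S$ lies on $\mathcal L-e_1$. They do not influence $\Phi$ on the lines before $\mathcal L$. For $z\in\mathcal L$ above their faces, $\Phi(z)$ is jointly affine in them, with slopes $(-1)^{z_1+k_1}\cD'\Phi(k)$.
\end{enumerate}

\begin{lem}\label{l:spread}
For each $\ell$ there are $b>2\ell+2m+2$ and $c_\ell>0$ such that the following holds for the scalar Cauchy problem at level $0$. If the data do not vanish identically in $Q_{2\ell}$, then each of $\cD\phi(be_1)$ and $\cD'\phi(be_1)$ is non-zero with probability at least $c_\ell$.
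\end{lem}

\begin{proof}
A cone path shows that some fixed site $x\in Q_{C\ell}$ with $x_1>2m+1$ has $\phi(x)\ne0$ with probability at least $c$. By (i) we can move from $x$ to $x+e_1$, losing a factor $\delta$ in the probability. Using (i) for $\cD'$ and then (ii), we can move from $x$ to $x+2e_1+jv$, for any $j\ge0$, losing $\delta^2$. By symmetry $v$ may be replaced by any $e_1\pm e_i$. If $b$ is a large multiple of $\ell$, at most $2b$ such moves reach any site of $Q_{m+1}(be_1)$. A last application of (i) ends the proof.
\end{proof}

\begin{lem}\label{l:LO}
Let $\xi_j\in\CC^s$ be vectors containing $J$ disjoint bases, and let $f\ne0$ be a polynomial on $\CC^s$ of degree at most $\Delta_0$. For distinct couplings $\omega_j$, the probability that $f(\sum\omega_j\xi_j)=0$ tends to zero as $J\to\infty$, uniformly in $f$ and the $\xi_j$.
\end{lem}

\begin{proof}
Let $n=\deg f\ge1$. Split the sum into $n$ parts, each containing at least $\lfloor J/n\rfloor$ bases, and take two independent copies of each part. By $n$ applications of the Cauchy--Schwarz inequality, the $2^n$-th power of our probability is at most the probability that $f$ vanishes at all $2^n$ mixed sums. In that case the polarisation of the top degree part of $f$ vanishes at the $n$ differences of the copies. Insert these differences one at a time. A non-zero linear map annihilates such a difference with probability at most $C\lfloor J/n\rfloor^{-1/2}$, by the Kolmogorov--Rogozin inequality.
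\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:generic}]
Say that $\Phi$ \emph{spans at} $w$ if its values at the sites of $Q_{2\ell}(w)$ with $x_1\in\{w_1,w_1+1\}$ span $\CC^s$. By the cone property, away from the boundary this holds whenever the values on $B_\ell(w)$ span. Part (a) follows from Lemmas~\ref{l:uniform} and~\ref{l:spread} with
\[
g=\mathbf 1\{\phi\text{ spans at }y-be_1\}\,\big(c_\ell-\mathbf 1\{\cD\phi(y)\ne0\}\big).
\]

For (b) let $\mathcal L$ be the line through the last face of $y+S$. For $1\le j\le J$ let $k^j$ be the site of height $y_1-2b(J+1-j)$ for which the first face of $k^j+S$ lies on $\mathcal L-e_1$. Put $\xi_j=\cD'\Phi(k^j)$. Let $\mathcal A$ be the event that $\Phi$ spans at no fewer than half of the points $k^j-be_1$. Consider a Cauchy problem far below all these points.

Expose the couplings in order of height. Suppose $\Phi$ spans at $k^j-be_1$, and a proper subspace of $\CC^s$ has been chosen in terms of $\xi_1,\dots,\xi_{j-1}$. Apply Lemma~\ref{l:spread} to a scalar component of $\Phi$ which annihilates this subspace. It shows that $\xi_j$ lies outside the subspace with conditional probability at least $c_\ell$. So on $\mathcal A$ the $\xi_j$ contain at least $c_\ell J/5s$ disjoint bases, up to a probability which tends to zero as $J\to\infty$.

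Next condition on all couplings except the $\omega_{k^j}$. By (ii) the $\xi_j$ are then fixed, and
\[
\Phi(y+\cdot)|_S=\varphi+\sigma\sum_j\pm\,\omega_{k^j}\xi_j
\]
with a fixed $\varphi$. By Lemma~\ref{l:LO}, the event $\mathcal A\cap\{(\pi,\Phi(y+\cdot)|_S)\in\cZ\}$ has probability at most $\varepsilon/4$ if $J$ is large. Apply Lemma~\ref{l:uniform} to its indicator minus $\varepsilon/4$. Finally, by double counting, $\mathcal A$ fails for at most $2N_\ell(\Phi)$ sites $y$ away from the boundary.
\end{proof}

\section{A local Wegner estimate}\label{s:local}

\begin{prop}\label{p:local}
Let $\gamma>0$ and $\ell\ge\ell_0(\gamma)$. In every medium in which $B_{2\ell}(w)$ consists of regular sites, with probability at least $1-\gamma$ in $B_{2\ell}(w)$,
\begin{equation}\label{e:local}
|\psi|_{B_\ell(w)}\le e^{\ell^{C_0+1}}\|A\psi\|_*\qquad\text{for all }\psi .
\end{equation}
\end{prop}

\begin{proof}
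Let $w=0$. Since we can inflate balls, it suffices to prove the following for arbitrarily large $r$ and some $K=K(r)$. If $B_{100r}$ is regular, then $|\psi|_{B_{20r}}\le K\|A\psi\|_*$ for all $\psi$, with probability at least $1-\gamma$ in $B_{100r}$.

We choose successively $\ell_1$, then $\varepsilon$ small, and then $\rho\ll\ell_2\ll r$, each depending on $\gamma$ and the previous ones. Put $B=B_{20r}$ and $X=Q_\rho$. Let $\Gamma\subset B_r(10re_1)$ be a cube with side comparable to $r$.

Suppose that there is no such $K$. Then there is a sequence of media, two-point laws and outer couplings for which the inequality fails with $K=1,2,\dots$, with probability more than $\gamma$. There are only finitely many configurations $\omega$ in $B_{100r}$. Passing to a subsequence, we may assume that the laws and potentials in $B_{100r}$ converge, that each event below is a fixed set of configurations, and that each bounded quantity below converges. Proposition~\ref{p:generic} will be applied to the limiting law.

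\emph{Step 1: resonant configurations.} Where the inequality fails, choose $\psi$ with $|\psi|_B=1$ and $\|A\psi\|_*\le1/K$. The limit $\psi^\omega$ is a non-zero solution on $B$. Inflate $B_{\ell_1}(w)$ for $w\in X\cup\Gamma$ until it covers $B$. By Markov's inequality, outside an event of probability $\gamma/4$, $\psi^\omega$ vanishes identically on at most a quarter of these balls in each of $X$ and $\Gamma$. Now apply Proposition~\ref{p:generic}(a). With probability at least $\gamma/2$, $\psi^\omega$ exists and $\cD\psi^\omega\ne0$ on a fraction at least $c_{\ell_1}/2$ of both $X$ and $\Gamma$.

Let $\omega^{xy}$ be $\omega$ with the couplings at $x$ and $y$ switched to their other values. Let $\mathcal R(\omega)$ be the set of pairs $(x,y)$ with $x+S\subset X$ and $y+S\subset\Gamma$ such that $\psi^{\omega^{xy}}$ exists and $\cD\psi^{\omega^{xy}}$ is non-zero at both $x$ and $y$. Switching a coupling changes probabilities by a factor of at least $\delta$. Hence
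\begin{equation}\label{e:lower}
\EE|\mathcal R|\ge\tfrac18\delta^2\gamma c_{\ell_1}^2|X||\Gamma|.
\end{equation}
We shall contradict this.

\emph{Step 2: the reference medium $A^X$.} Inflate $B_\rho$ and use \eqref{e:ward}. Outside probability $e^{-c\sqrt\rho}$,
\begin{equation}\label{e:ref}
|G^Xf|_B\le C_r\|f\|_*\qquad\text{for all }f .
\end{equation}
In particular the columns $G^X\delta_x$, $x\in X$, are bounded on $B$.

For each $y$, the block of $G^X$ on $y+S\subset\Gamma$ is bounded outside probability $Ce^{-c\sqrt\rho}$. Indeed, for $z\in y+S$ apply Corollary~\ref{c:shell}, centred at $z$, to $\phi=G^X\delta_z$, with the source set $\{z\}$ and the ball $B_\rho$. By \eqref{e:ward}, $|\phi|\le C_r|\phi(z)|^{1/2}$ on the shell. Cone paths leading away from $z$ extend this bound to $y+S$. In particular $|\phi(z)|\le C_r$.

Denote the limits of these matrix elements by $\mathsf G$. Let $W\subset\CC^X$ be the span of the rows $\mathsf G(z,X)$, $z\in B\setminus X$. Write $\mathsf G(z,X)=\iota\Phi(z)$, where $\iota\colon\CC^s\to W$ is an isomorphism. Then $\Phi$ is a solution on $\Gamma$. Apply Corollary~\ref{c:shell} with the source set $X$ and a ball $B_{\ell_2}(w)\subset\Gamma$. Outside probability $e^{-c\sqrt{\ell_2}}$, a combination of the columns which vanishes on this ball vanishes on $B\setminus B_{4r}$. By the cone property it then vanishes on $B\setminus X$. Thus, on the event \eqref{e:ref}, the expectation of $N_{\ell_2}(\Phi)$ is at most $e^{-c\sqrt{\ell_2}}|\Gamma|$.

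\emph{Step 3: a finite matrix.} Fix $\omega$ and $y$ for which the bounds of Step 2 hold. Let $U_k$ be the change of the potential caused by switching $\omega_k$. For $(x,y)\in\mathcal R(\omega)$ put $\psi_x=\psi^{\omega^{xy}}$ and
\[
\alpha_x=(\ii-q-U_x)\chi_X\psi_x,\qquad\beta_x=-U_y\psi_x .
\]
Here $q$ is the regular potential for $\omega$. The resolvent identity and \eqref{e:ref} give $\psi_x=\mathsf G(\alpha_x+\beta_x)$ on $X\cup(y+S)$. Identify $y+S$ with $S$. Then $(\alpha_x,\beta_x)$ lies in the kernel of the symmetric matrix
\[
\mathcal M_x=\begin{pmatrix}M_x&\iota\varphi\\(\iota\varphi)^T&M\end{pmatrix},\qquad
\begin{aligned}M_x&=\mathsf G|_{X\times X}-(\ii-q-U_x)^{-1},\\M&=\mathsf G|_{(y+S)\times(y+S)}+U_y^{-1},\end{aligned}
\]
where $\varphi$ has the columns $\Phi(y+a)$, $a\in S$. Moreover $\sigma^T\beta_x\ne0$, because $\cD\psi_x(y)\ne0$. The parameter $\pi=(\iota,(M_x)_x)$ does not depend on $y$. We know nothing about $M$ and shall eliminate it.

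For arbitrary $\pi$ and $\varphi$, say that $(\pi,\varphi)\in\cZ$ if there are a symmetric $M$ and vectors $(\alpha_x,\beta_x)\in\ker\mathcal M_x$, possibly zero, such that the vectors $(\sigma^T\beta_x)\,\iota^T\alpha_x$ span a space of dimension more than $|S|^2$. This defines a constructible set for each $s\le|X|$.

We claim that $\cZ$ is thin. Fix $(\pi,\varphi)$, and let $\mathcal V$ be the constructible set of pairs $(M,\xi)$ for which the above condition holds with $\varphi+\sigma\xi$ in place of $\varphi$. Take a smooth point of a top-dimensional stratum of $\mathcal V$ on which the ranks of all $\mathcal M_x$ are constant. If a symmetric matrix has constant rank along a curve, its derivative vanishes as a quadratic form on the kernel. So all tangent vectors satisfy
\[
\beta_x^T\dot M\beta_x+2(\sigma^T\beta_x)\,\alpha_x^T\iota\,\dot\xi=0 .
\]
More than $|S|^2$ of these conditions are independent, whereas $M$ has at most $|S|^2$ entries. Hence $\dim\mathcal V<s$, which proves the claim.

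\emph{Step 4: independence.} Suppose that $(x_i,y)\in\mathcal R(\omega)$ for sites $x_1,\dots,x_n$ on distinct lines, where $n=|S|^2+|S|+1$. We show that then $(\pi,\varphi)\in\cZ$. Since $\beta_x$ has $|S|$ entries, it is enough to see that the pairs $(\iota^T\alpha_{x_i},\beta_{x_i})$ are linearly independent.

Suppose that a combination with coefficients $t_i$, not all zero, vanishes. Then $\phi=\mathsf G\sum t_i\alpha_{x_i}$ is supported in $X$ and equals $\sum t_i\psi_{x_i}$ there. Therefore
\[
(\Delta+q)\phi=-\sum_it_iU_{x_i}\psi_{x_i}.
\]
On the last line where the right side is non-zero only one index $i$ contributes. The alternating sum along this line is a non-zero multiple of $\cD\psi_{x_i}(x_i)$, so it is non-zero. In particular $\phi\ne0$. Let $\mathcal L$ be the last line on which $\phi$ is non-zero. The last line on which the left side is non-zero is $\mathcal L+e_1$. There the left side equals $\phi(\cdot-e_1)+\phi(\cdot-e_2)$, whose alternating sum is zero. This is a contradiction.

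\emph{Step 5: counting.} If $(\pi,\varphi)\notin\cZ$, the sites $x$ with $(x,y)\in\mathcal R(\omega)$ thus lie on fewer than $n$ lines. So there are at most $C\rho$ of them. The remaining $y$ are counted by Proposition~\ref{p:generic}(b), used for each $s\le|X|$ with $\varepsilon/|X|$. Together with Step 2 this gives
\[
\EE|\mathcal R|\le C|X||\Gamma|\big(\rho^{1-d}+e^{-c\sqrt\rho}+e^{-c\sqrt{\ell_2}}+\varepsilon\big).
\]
As $d\ge2$, this contradicts \eqref{e:lower} for our choice of parameters.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:quasi}}\label{s:proof}

We need to locate many different values of a Lipschitz function at a bounded cost for each. The length of a tuple $\mathbf s$ is denoted by $|\mathbf s|$.

\begin{lem}\label{l:tree}
Let $M\ge2$ and $j\ge1$ be integers and $\gamma=1/(8M^2)$. There is a set $\mathcal T_j$ of non-empty tuples in $\{0,\dots,M^j\}$ with $\sum_{\mathbf s\in\mathcal T_j}\gamma^{|\mathbf s|}\le1/(2M)$ and the following property. Let $h$ be $1$-Lipschitz on $\{0,\dots,M^j\}$, and let $I$ be a closed interval of length at least $3^{j-1}$ between $h(0)$ and $h(M^j)$. Then some $\mathbf s\in\mathcal T_j$ satisfies $h(s_i)\in I$ and $h(s_i)\ge h(s_{i+1})+1$ for all $i$.
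\end{lem}

\begin{proof}
Let $\mathcal T_1$ consist of the single points. Let $\mathcal T_{j+1}$ consist of the single points $aM^j$, $0\le a\le M$, and of the concatenations of $aM^j+\mathbf s$ and $aM^j+\mathbf s'$ with $0\le a<M$ and $\mathbf s,\mathbf s'\in\mathcal T_j$. The sum is at most $(M+1)\gamma+M(2M)^{-2}\le1/(2M)$. If no $h(aM^j)$ lies in $I$, two consecutive ones lie on opposite sides of $I$. Apply the induction hypothesis on that subinterval to the upper and the lower third of $I$.
\end{proof}

For large $t$ put $\ell=\lfloor t^{1/(2C_0+4)}\rfloor$ and $\tau=\ell^{C_0+2}\le\sqrt t$. For a cube $\Lambda$ let $\Lambda^\circ$ be the set of $w$ with $Q_{6\ell}(w)\subset\Lambda$.

\begin{prop}\label{p:global}
There is a $\kappa>0$ such that for every $p$ and $t\ge t_0(p)$ the following holds. Let $\Lambda$ be a cube of side at most $t^p$ consisting of regular sites. With probability at least $1-\exp(-t^\kappa)$, for all $\psi$ and all $w,w'\in\Lambda^\circ$,
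\begin{equation}\label{e:global}
|\psi|_{B_\ell(w)}\le e^{t/3}\big(|\psi|_{B_\ell(w')}+\|A\psi\|_*\big).
\end{equation}
\end{prop}

\begin{proof}
Put $h(w)=\log(|\psi|_{B_\ell(w)}+\|A\psi\|_*)$. By Proposition~\ref{p:harnack}, outside probability $|\Lambda|e^{-c\sqrt\ell}$, the function $h$ changes by at most $2\ell^{C_0}$ between neighbouring sites of the cube $\{w:Q_{2\ell}(w)\subset\Lambda\}$, for all $\psi\ne0$. Assume this. Let $j=\lfloor\frac15\log t\rfloor$, and choose $M=M(p)$ with $M^j\ge t^p$. Put $\gamma=1/(8M^2)$ and $J=\lfloor t^{1/5}\rfloor$.

If \eqref{e:global} fails, the values of $h$ at the ends of some axis-parallel segment in $\Lambda^\circ$ differ by at least $t/3d$. Between these values there is room for $J$ intervals of length $3^{j-1}\tau$, at distance at least $\tau$ from each other and from the two values. Continue $h$ as a constant beyond the segment and apply Lemma~\ref{l:tree} to $h/\tau$ for each interval. We obtain points $w_1,\dots,w_K$ on the segment, given by a concatenation of $J$ tuples from $\mathcal T_j$, with
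\[
h(w_{i+1})\le h(w_i)-\tau,\qquad\log\|A\psi\|_*\le h(w_K)-\tau .
\]
By the Lipschitz bound the cubes $Q_{3\ell}(w_i)$ are disjoint, and $|\psi|\le\exp(h(w_i)+C\ell^{C_0+1})$ on $Q_{3\ell}(w_i)$. Let $A_i$ be the medium in which the cubes with index greater than $i$ are absorbing. Then
\[
\|A_i\psi\|_*\le e^{h(w_i)-\tau/2},\qquad|\psi|_{B_\ell(w_i)}\ge\tfrac12e^{h(w_i)}.
\]
So for every $i$ the event $\mathcal E_i$ occurs that \eqref{e:local} fails for $A_i$ at $w_i$.

Now fix points $w_1,\dots,w_K$ with disjoint cubes. The events $\mathcal E_1,\dots,\mathcal E_{i-1}$ do not depend on the couplings in $B_{2\ell}(w_i)$. By Proposition~\ref{p:local}, $\mathcal E_i$ has probability at most $\gamma$ in that ball. Hence $\PP(\bigcap_i\mathcal E_i)\le\gamma^K$. Summing over starting points, directions and concatenations gives at most $2d|\Lambda|(2M)^{-J}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quasi}]
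Let $t=L^\beta$ and $\eta=e^{-t}$, and let $\Lambda$ be the cube of side $5L$ concentric with $\Lambda_L$. A normalised $\psi$ as in the theorem has $\|A\psi\|_*\le2e^{-t/2}$. It is at least $(L+1)^{-d/2}$ in modulus at some site, and it vanishes on a ball $B_\ell(w')$ with $w'\in\Lambda^\circ$. This violates \eqref{e:global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $t=|\log\epsilon|$, $\eta=\epsilon$ and $\Lambda=\Lambda_L$. Let $\mathcal N$ be the trace in question. If $t>L$ we enlarge the interval so that $t=L$.

Suppose first that $t\le L\le t^{2p+2}$; we show $\EE\mathcal N\le\gamma$. A normalised $\psi$ in the spectral subspace has $\|A\psi\|\le2e^{-t}$ and $\|A\psi\|_*\le2e^{-t/2}$. Start at a maximum of $|\psi|$. For $i=1,\dots,d$ follow a cone path of $20\cdot3^{d-i}\ell$ steps in that direction $\pm e_i$ which points towards the centre. This ends at a site of $\Lambda^\circ$ with $|\psi|\ge e^{-C\ell}(L+1)^{-d/2}$. On the event \eqref{e:global} it follows that
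\[
|\psi|_{B_\ell(w_0)}\ge e^{-2t/5},
\]
where $w_0$ is a central site. This is incompatible with \eqref{e:local}. So for any $\gamma'>0$ and large $t$, on that event $\mathcal N=0$ outside probability $\gamma'$.

For $C_0\le R<\ell$ inflate $B_R(w_0)$ to radius $\ell$. Outside probability $e^{-c\sqrt R}$, no such $\psi$ vanishes on $B_R(w_0)$, so that $\mathcal N\le|B_R|$. Also $\mathcal N\le|B_\ell|$ on the whole event \eqref{e:global}. Therefore
\[
\EE\mathcal N\le\gamma'|B_R|+\sum_{R'\ge R}|B_{R'+1}|e^{-c\sqrt{R'}}+(L+1)^d\exp(-t^\kappa).
\]
This is at most $\gamma$ if we choose $R$, then $\gamma'$, and then $L_0$.

If $L>t^{2p+2}$, cut $\Lambda_L$ into cubes of side $\lfloor t^{p+1}\rfloor$ and a remainder of volume at most $CL^dt^{-p-1}$. The decoupling has rank at most $CL^dt^{-p-1}$, and the first case applies to each cube. Thus $\EE\mathcal N\le CL^dt^{-p-1}\le L^dt^{-p}$.
\end{proof}

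\section{Discussion: Dimension one and open questions}

The example of Theorem~\ref{t:one} is a singularity of the kind found by Dyson \cite{Dyson}. The same lower bound was proved for a random displacement model in \cite{BLS}.

\begin{proof}[Proof of Theorem~\ref{t:one}]
Here $V_\omega(x)=\frac34(\omega_{x-1}-\omega_x)$ and $2^{\pm\omega_x}=\frac54\pm\frac34\omega_x$. Hence the function defined by $\phi(0)=1$ and $\phi(x+1)=2^{\omega_x}\phi(x)$ solves $H_\omega\phi=\frac52\phi$. Its binary logarithm is a simple random walk. With probability at least $c$, this walk rises by $\sqrt L$ on the first half of $\Lambda_L$ and falls by $\sqrt L$ on the second half. Then $\psi=\chi_{\Lambda_L}\phi$ satisfies $\|(H_\omega-E)\psi\|\le C2^{-\sqrt L}\|\psi\|$, which proves the second claim. Translates of $\Lambda_L$ by multiples of $2L$ give orthogonal approximate eigenfunctions with orthogonal errors. These have density at least $c/L$. Taking $L$ of order $|\log\epsilon|^2$ proves the first claim.
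\end{proof}

In this example one solution satisfies fixed boundary conditions for all configurations at once. Proposition~\ref{p:local} shows that no alloy in higher dimension behaves in this way.

Some questions remain open here. We do not prove H\"older continuity of the integrated density of states, and we get no rate for the term $\gamma$ in Theorem~\ref{t:main}. Theorem~\ref{t:quasi} has the strength required in a multiscale analysis such as \cite{vDK}, but it concerns approximate eigenfunctions rather than Dirichlet eigenvalues. We have not carried out that analysis and claim no localisation result. Finally, the finite support of $u$ is used throughout.

\end{document}
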